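\documentclass[12pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\mean}{\mathbf{m}}
\newcommand{\KL}{\mathbf{K}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Hess}{\mathrm{Hess}\,}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Glauber versus Kawasaki in the continuum:\\ logarithmic Sobolev inequalities for the\\ conservative $\vp^4_2$ and $\vp^4_3$ models}
\author{Claude}
\date{Autonomous unpublished manuscript}

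\begin{document}
\maketitle

\begin{abstract}
We prove a logarithmic Sobolev inequality for the renormalised $\vp^4$ measure in dimensions two and three, conditioned on its magnetisation. The constant is uniform in the lattice spacing. It is also uniform in the volume as soon as the susceptibility is bounded, that is, in the whole high temperature phase. The Kawasaki (stochastic Cahn--Hilliard) dynamics on a torus of side $L$ therefore relaxes in entropy at rate at least $cL^{-2}$, and the inequality passes to the continuum limit. The non-convex part of the Hamiltonian diverges in this limit, so the known criteria for conservative systems do not apply. The proof rests on an exact Feynman--Kac formula for the error in the equivalence of ensembles along a stochastic localisation.
\end{abstract}

\section*{Introduction}

For a probability measure $Q$ on a Euclidean space, write $\bE_Q$, $\Var_Q$ and $\Cov_Q$ for the expectation, variance and covariance, and set $\Ent_Q(f):=\bE_Q(f\log f)-\bE_Q(f)\log\bE_Q(f)$. The measure $Q$ satisfies a logarithmic Sobolev inequality with constant $\cL$ if, for all smooth $f$,
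\[
\Ent_Q(f^2)\leq\cL\,\bE_Q|\nabla f|^2 .
\]
This implies the Poincar\'e inequality $\Var_Q(f)\leq\frac12\cL\,\bE_Q|\nabla f|^2$. When $Q$ is a Gibbs measure, these inequalities govern the relaxation of the Glauber dynamics. The Kawasaki dynamics conserves the total spin, and its equilibria are the canonical measures, obtained by conditioning $Q$ on that quantity. As stressed by Chafa\"{\i} \cite{Ch}, a volume independent inequality for the canonical measures gives at once the diffusive rate $L^{-2}$ for the Kawasaki dynamics in a box of side $L$.

The problem of finding such inequalities for unbounded spins goes back to Varadhan \cite{Va}. Without interaction, bounded perturbations of a quadratic potential were treated in \cite{LPY,Ch,GOVW}, the first two papers using the martingale method of Lu and Yau \cite{LY}. Perturbations of uniformly convex potentials were treated by Caputo \cite{Ca} for the Poincar\'e inequality and by Menz and Otto \cite{MO} for the logarithmic Sobolev inequality. Weak interactions were added in \cite{Me,BM}, and finite range interactions in dimension one in \cite{KM}. In all these results the constant depends on the size of the non-convex part of the single site potential.

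We consider a model in which this size tends to infinity. Let $d\in\{2,3\}$, $L\geq1$ and $0<\ve\leq1$, with $L/\ve$ an even integer. Let $\dT:=\ve\dZ^d/L\dZ^d$ and write $\int$ for $\ve^d\sum_{x\in\dT}$. We equip $E:=\dR^\dT$ with the inner product $(f,g):=\int fg$. The norm $|\cdot|$, the gradient $\nabla$ and Brownian motions on $E$ all refer to this inner product. Let $\Delta^\ve$ be the lattice Laplacian and $G_t$ the convolution kernel of $(1+t-\Delta^\ve)^{-1}$. For $\lambda>0$ and $b\in\dR$, the $\vp^4_d$ measure is $d\nu\propto e^{-H(\vp)}d\vp$, where
\[
H(\vp):=\frac12(\vp,-\Delta^\ve\vp)+\int\Bigl(\frac\lambda4\vp^4+\frac{b+a_\ve}2\vp^2\Bigr),
\qquad a_\ve:=-3\lambda G_0(0)+6\lambda^2\!\int G_0^3 .
\]
The counterterm $a_\ve$ tends to $-\infty$, like $-\log(1/\ve)$ if $d=2$ and like $-1/\ve$ if $d=3$. The susceptibility and the canonical measures are
\[
\chi^{\ve,L}:=\int\bE_\nu(\vp_0\vp_x),\qquad
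\mu_m:=\nu\Bigl(\;\cdot\;\Bigm|\;L^{-d}\!\int\vp=m\Bigr),\quad m\in\dR .
\]
For fixed $L$, the susceptibility is bounded in $\ve$, whatever $\lambda$ and $b$. It is bounded in both $\ve$ and $L$ for $b$ above a critical value, and this defines the high temperature phase. We refer to \cite{BD} for these facts. In that paper Bauerschmidt and Dagallier prove that $\nu$ satisfies a logarithmic Sobolev inequality uniformly in $\ve$ and $L$ if and only if $\chi^{\ve,L}$ is bounded.

Less is known in the conservative case. Bauerschmidt and Bodineau \cite{BB} treat the Kawasaki dynamics of the continuum sine-Gordon model, through a direct analysis of its renormalised potential. The two-dimensional stochastic Cahn--Hilliard equation is constructed and studied in a fixed volume in \cite{RYZ}. The method of \cite{BD} rests on a correlation inequality of Ding, Song and Sun \cite{DSS}, which is lost under conditioning, because the constraint acts as an infinitely strong antiferromagnetic coupling. The same obstacle is met for the Ising model in \cite{BBD}. Our main result shows that the condition which is optimal for the Glauber dynamics is sufficient for the Kawasaki dynamics.

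\begin{thm}\label{th:main}
Let $d\in\{2,3\}$, $\lambda>0$, $b\in\dR$ and $\bar\chi,m_0>0$. There exists a constant $\cL$, depending only on these five parameters, with the following property. For all $\ve$ and $L$ such that $\chi^{\ve,L}\leq\bar\chi$, all $|m|\leq m_0L^{1/10}$ and all smooth $f$,
\begin{equation}\label{in:main}
\Ent_{\mu_m}(f^2)\leq\cL\,\bE_{\mu_m}|\Pi\nabla f|^2,
\end{equation}
where $\Pi$ is the orthogonal projection onto the functions with zero mean.
\end{thm}

In particular, the same constant serves for every magnetisation once $L\geq|m|^{10}$. The Kawasaki dynamics is the lattice stochastic Cahn--Hilliard equation
\[
d\vp=\Delta^\ve\nabla H(\vp)\,dt+\sqrt2\,(-\Delta^\ve)^{1/2}dB_t .
\]
It is reversible for $\mu_m$, with Dirichlet form $\bE_{\mu_m}(\nabla f,-\Delta^\ve\nabla f)$. Since $-\Delta^\ve\geq16L^{-2}\,\Pi$, we obtain the diffusive bound.

\begin{cor}\label{co:kaw}
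Under the assumptions of Theorem \ref{th:main},
\[
\Ent_{\mu_m}(f^2)\leq\frac{\cL}{16}\,L^2\;\bE_{\mu_m}(\nabla f,-\Delta^\ve\nabla f).
\]
Hence the relative entropy along the Kawasaki dynamics decays at rate at least $64/(\cL L^2)$, uniformly in $\ve$.
\end{cor}

The result survives the continuum limit. Fix $L$, and let $\nu^L$ be a limit in law of the Fourier coefficients of $\vp$, along a sequence $\ve\to0$ for which $\chi^{\ve,L}\leq\bar\chi$. Let $\mu^L_m$ be its conditional laws given the spatial mean. A cylinder function is a smooth bounded function, with bounded gradient, of finitely many non-zero Fourier modes.

\begin{cor}\label{co:cont}
For almost every $m$ (for the law of the mean) with $|m|\leq m_0L^{1/10}$, and every cylinder function $f$,
\[
\Ent_{\mu^L_m}(f^2)\leq\cL\,\bE_{\mu^L_m}\Bigl\|\frac{\delta f}{\delta\vp}\Bigr\|_{L^2}^2
\leq\frac{\cL L^2}{4\pi^2}\,\bE_{\mu^L_m}\Bigl\|\nabla_x\frac{\delta f}{\delta\vp}\Bigr\|_{L^2}^2 .
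\]
\end{cor}

We use the stochastic localisation of Eldan \cite{El}, in the form given by Chen and Eldan \cite{CE}. It is closely related to the Polchinski flow of \cite{BB,BD}. It requires covariance bounds for the canonical measure with an added mass $t$ and an external field, and these bounds must be sharp as $t\to\infty$. As in the local Cram\'er theorem of \cite{GOVW,MO}, we compare the canonical free energy with a Legendre transform of the grand canonical one. There are two new ingredients.

The first is an exact formula for the difference between these two free energies (Lemma \ref{le:fk}). It replaces Fourier analysis, which is not available for the rough fields that occur here. The second is a lower bound on the variance of the conserved mode (Lemma \ref{le:var}). The Cram\'er--Rao bound is not enough in dimension three, where it degenerates like $1/\log(1/\ve)$. We use instead the positivity of correlations, which bounds this variance from below by the fluctuations at short distances. Together the two ingredients give the sharp covariance bound outside a set of fields whose probability is of order $\exp(-ct^{9/8})$. Because $9/8>1$, the exceptional fields can be paid for with a small part of the entropy.

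The paper is organised as follows. Section \ref{se:pre} collects the estimates on the unconditioned measure. Section \ref{se:llt} proves a local limit theorem. Section \ref{se:def} derives a logarithmic Sobolev inequality with a defect, and Section \ref{se:ls} removes the defect by means of a Poincar\'e inequality.

Two questions are left open. We expect \eqref{in:main} to hold for all $m$ in a fixed volume, as it does in \cite{LPY,Ch,MO}. This seems to require a quantitative form of the mass generated by a large magnetisation. Also, our constant is far from the expected one as the critical point is approached.

\section{Preliminaries to the proof of Theorem \ref{th:main}}\label{se:pre}

The constants $C,c>0$ depend only on $d,\lambda,b,\bar\chi,m_0$, and may change from line to line. We write $\mean(\sigma)$ for the barycentre of a probability measure $\sigma$ on $E$, $\KL$ for the relative entropy and $W_2$ for the quadratic Wasserstein distance. Set
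\[
e:=L^{-d/2}\,1,\qquad s:=(e,\vp),\qquad s_0:=mL^{d/2},
\]
so that $|e|=1$ and the constraint reads $s=s_0$. Fix $\zeta\in(0,1]$, let $\gamma_\zeta$ be the centred Gaussian density with variance $\zeta$, and define
\[
d\mu\propto\gamma_\zeta(s-s_0)\,d\nu .
\]
We shall prove, with $\cL$ independent of $\zeta$, that
\begin{equation}\label{in:soft}
\Ent_\mu(f^2)\leq\cL\,\bE_\mu|\nabla f|^2 .
\end{equation}
Theorem \ref{th:main} follows by taking $f$ constant in the direction $e$ and letting $\zeta\to0$.

For $t\geq0$ and $h\in E$, define $d\sigma_{t,h}\propto e^{(h,\vp)-t|\vp|^2/2}d\sigma$. Let
\[
\Lambda_t(h):=\log\bE_\nu\,e^{(h,\vp)-t|\vp|^2/2},\qquad A:=\Hess\Lambda_t(h),\qquad v:=(e,Ae).
\]
Thus $A$ is the covariance operator of $\nu_{t,h}$, and $v$ is the variance of $s$. We also use
\[
n=n_t:=L^2(1+t),\qquad \tau=\tau_t:=\min(1+t,\ve^{-2}),\qquad \bar n:=L^2\tau\leq n,
\]
and the threshold
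\[
R_t:=L^{-1}\max\bigl(\bar n^{9/16},\,n^{3/8}\bigr).
\]
It is non-decreasing in $t$, and it satisfies
\begin{equation}\label{in:R}
\tau^{1/2}n^{1/24}\leq R_t\leq n,\qquad\qquad
R_t\geq cL^{1/8}(1+t)^{9/16}\quad\text{if }t\leq C\ve^{-2}.
\end{equation}

\medskip\noindent\textbf{Known estimates.}
Let $S_t(x):=\bE_{\nu_{t,0}}(\vp_0\vp_x)$. We use the following published results.
\begin{itemize}
\item[(A)] For all $t,h,x,y$, one has $0\leq\Cov_{\nu_{t,h}}(\vp_x,\vp_y)\leq S_t(x-y)$. This is the FKG inequality together with the inequality of \cite{DSS}, in the form given in \cite[Section 2]{BD}.
\item[(B)] There exist $t_0$ and an integrable function $p$ on $[t_0,\infty)$, depending only on $d,\lambda,b$, such that $\int|S_t-G_t|\leq p(t)$ for $t\geq t_0$. This is \cite[Proposition 4.1]{BD}, whose parameter is our $1/t$. It is based on the skeleton inequalities of \cite{BFS}.
\item[(C)] By the Griffiths inequalities, $S_t$ is non-increasing in $t$, and $\bE_{\nu_{0,h}}(\vp_0\vp_x)\geq S_0(x)$ for constant $h$. By the infrared bound \cite{FSS}, $0\leq\widehat S_t(k)\leq1/\omega(k)$, where $\omega$ is the symbol of $-\Delta^\ve$.
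\end{itemize}
Put $\chi=\chi_t:=\max\bigl(\int S_t,(1+t)^{-1}\bigr)$. Then (A), (B), (C) and $\chi^{\ve,L}\leq\bar\chi$ give, for all $h$ and $u\geq t$,
\begin{equation}\label{in:chi}
\|A\|\leq\chi_t\leq\frac C{1+t},\qquad\int_t^u\chi_r\,dr\leq\log\frac{1+u}{1+t}+C .
\end{equation}
Next, $\operatorname{tr}A^2\leq\sum_k\min(\chi_t,1/\omega(k))^2$. This sum is at most $CL^d(1+t)^{-1/2}$, and also at most $(L/\ve)^d\chi_t^2$. Similarly $S_0(0)\leq L^{-d}\sum_k\min(\bar\chi,1/\omega(k))$. Hence
\begin{equation}\label{in:hs}
\int_0^u\sup_h\operatorname{tr}A^2\,dt\leq CL^d\tau_u^{1/2},\qquad S_0(0)\leq G_0(0)+C .
\end{equation}
Finally $\Hess H\geq-C/\ve$, and $\int G_0^3$ is at most $C$ if $d=2$ and at most $C/\ve$ if $d=3$.

\medskip\noindent\textbf{Localisation.}
Let $\sigma$ be $\mu$ or one of the $\nu_{t,h}$. If $\vp$ has law $\sigma$ and $h_u:=u\vp+B_u$, then the conditional law of $\vp$ given $(h_r)_{r\leq u}$ is $\sigma_u:=\sigma_{u,h_u}$. Its barycentre is a martingale, whose diffusion matrix is the covariance of $\sigma_u$. For $f$ smooth, bounded and Lipschitz, with $q:=f^2\sigma$ a probability measure in the first case, set
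\[
\mathsf H(u):=\bE_q\KL(q_u|\sigma_u),\qquad \mathsf V(u):=\bE_\sigma\Var_{\sigma_u}(f).
\]
The subscripts $q$ and $\sigma$ indicate the law of $\vp$. The basic identities of the method \cite{El,CE} give
\begin{equation}\label{eq:loc}
-\mathsf H'(u)=\tfrac12\bE_q|\mean(q_u)-\mean(\sigma_u)|^2,\qquad
-\mathsf V'(u)\leq\bE_\sigma\bigl(\|\Cov_{\sigma_u}\|\Var_{\sigma_u}(f)\bigr).
\end{equation}
The Hamiltonian of $\sigma_u$ has Hessian at least $u-C/\ve$. The Bakry--\'Emery criterion therefore yields
\begin{equation}\label{in:end}
\limsup_{u\to\infty}u\mathsf H(u)\leq2\bE_\sigma|\nabla f|^2,\qquad
\limsup_{u\to\infty}u\mathsf V(u)\leq\bE_\sigma|\nabla f|^2 .
\end{equation}

\begin{lem}\label{le:nu}
The measure $\nu_{t,h}$ satisfies a logarithmic Sobolev inequality with constant $C\chi_t$, and $W_2(\cdot,\nu_{t,h})^2\leq C\chi_t\KL(\cdot|\nu_{t,h})$. If two polynomials $F,F'$ depend on sets of sites at distance at least $D$, then
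\begin{equation}\label{in:decay}
|\Cov_{\nu_{t,h}}(F,F')|\leq C\chi_t\,e^{-c\sqrt{\tau}D}\,\|\nabla F\|_2\|\nabla F'\|_2 .
\end{equation}
\end{lem}

\begin{proof}
The first claim is the argument of \cite{BD}. By \eqref{in:chi}, linear functions are sub-Gaussian with variance $\chi_{t+u}$ under $(\nu_{t,h})_u$. The entropy inequality and \eqref{eq:loc} give $-\mathsf H'(u)\leq\chi_{t+u}\mathsf H(u)$, and we conclude with \eqref{in:chi} and \eqref{in:end}. The transport inequality follows by \cite{OV}.

Let $\mathbf L$ be the Glauber generator of $\nu_{t,h}$, and $\Gamma\geq c(1+t)$ its spectral gap. Let $\mathbf W:=-\mathbf L+\Hess H+t$, acting on vector fields. We have $\nabla e^{u\mathbf L}=e^{-u\mathbf W}\nabla$, and the Helffer--Sj\"ostrand formula \cite{He} reads $\Cov(F,F')=\bE(\nabla F,\mathbf W^{-1}\nabla F')$.

The off-diagonal entries of $\Hess H$ are non-positive, so $e^{-u\mathbf W}$ preserves positivity. For a bounded vector field $V$, the components of $e^{-u\mathbf W}V$ are thus dominated by a multiple of those of $e^{-u\mathbf W}e=\nabla e^{u\mathbf L}s$. The $L^2$ norm of the latter is at most $e^{-\Gamma u}$. Hence $\mathbf W\geq\Gamma$.

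We finish with the argument of Combes and Thomas \cite{CT}. Let $\omega_x$ be $c\sqrt\tau$ times the distance from $x$ to the sites on which $F'$ depends. Conjugating $\mathbf W$ by the multiplication by $e^{\omega_x}$ changes its symmetric part by at most $2d\ve^{-2}(\cosh(c\sqrt\tau\ve)-1)$, which is at most $\Gamma/2$ for small $c$. The conjugated operator thus has an inverse of norm at most $2/\Gamma$, which gives \eqref{in:decay}.
\end{proof}

We now introduce a quantity which measures how degenerate the conserved mode can be. Let $r$ range over the numbers $2^j\ve\leq1$, $j\geq0$, and let $k_r$ be the indicator of a cube of side $r$, normalised by $\int k_r=1$. For a probability measure $\sigma$ on $E$ and $\alpha>0$, set
\[
g_0(\sigma):=L^{-d/2}|\mean(\sigma)|,\qquad
g_r(\sigma):=L^{-d/2}\bigl(\bE_\sigma|k_r*(\vp-\mean(\sigma))|^2\bigr)^{1/2},
\]
\[
\rho^\alpha(\sigma):=g_0(\sigma)\ \text{ if }d=2,\qquad
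\rho^\alpha(\sigma):=\max\Bigl(g_0(\sigma),\ \max_r\bigl(\alpha r^{-1/2}-g_r(\sigma)\bigr)\Bigr)\ \text{ if }d=3 .
\]
All these functionals are $1$-Lipschitz for $W_2$, and $\rho^\alpha$ is non-decreasing in $\alpha$. Only three values of $\alpha$ will be used, so we let the constants depend on $\alpha$.

\begin{lem}\label{le:var}
\emph{(i)} For all $t$ and $h$, with $\rho:=\rho^\alpha(\nu_{t,h})$, one has $1/v\leq C(1+t+\rho^{2d-2})$.

\emph{(ii)} There exists $\alpha_0>0$ such that $\rho^{4\alpha_0}(\nu_{0,h})\leq C+g_0(\nu_{0,h})$ for every constant field $h$.
\end{lem}

\begin{proof}
(i) Let $H_{t,h}$ be the Hamiltonian of $\nu_{t,h}$ and $J:=\bE\,\partial_e^2H_{t,h}$. Integration by parts gives $\Cov(s,\partial_eH_{t,h})=1$ and $\Var(\partial_eH_{t,h})=J$. By the Cauchy--Schwarz inequality, (A) and \eqref{in:hs},
\begin{equation}\label{in:cr}
\frac1v\leq J=t+b+a_\ve+3\lambda L^{-d}\,\bE|\vp|^2\leq t+3\lambda\rho^2+C\ve^{2-d}.
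\end{equation}
This settles the case $d=2$. Let $d=3$, and let $\tilde k_r$ be the convolution of $k_r$ with its reflection. Then $0\leq\tilde k_r\leq r^{-3}$. The covariances are non-negative, so
\[
g_r^2=L^{-3}\iint\tilde k_r(x-y)\Cov(\vp_x,\vp_y)\leq r^{-3}v .
\]
Put $z:=1+\rho$. If $\alpha\ve^{-1/2}<2z$, then \eqref{in:cr} suffices. Otherwise take the largest $r$ with $\alpha r^{-1/2}\geq2z$. Then $r\geq cz^{-2}$ and $g_r\geq z$, whence $v\geq cz^{-4}$.

(ii) Only $d=3$ needs a proof. By translation invariance and (C), $g_r^2\geq\int\tilde k_rS_t-g_0^2$ for every $t$. Since $p$ is integrable, we can choose $t\in[r^{-2},2r^{-2}]$ with $p(t)=o(r^2)$ as $r\to0$. Let $\phi$ be equal to $1$ on the cube and decrease linearly to $0$ at distance $r$ from it. Then
\[
\int\tilde k_rG_t=\bigl(k_r,(1+t-\Delta^\ve)^{-1}k_r\bigr)\geq\frac{(k_r,\phi)^2}{(\phi,(1+t-\Delta^\ve)\phi)}\geq\frac cr .
\]
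By (B), $\int\tilde k_rS_t\geq c/r-r^{-3}p(t)\geq c/(2r)$ for $r$ below a constant. The other values of $r$ are absorbed in $C$.
\end{proof}

The next lemma says that $s$ is almost Gaussian below the threshold $R_t$. The cumulants are compared with $v$, which may be much smaller than $\chi$. We write $\kappa_i(y)$ for the joint cumulant under $\nu_{t,h}$ of $i-1$ copies of $s$ and of $(y,\vp)$.

\begin{lem}\label{le:cum}
Let $M\geq1$ and assume that $\rho^\alpha(\nu_{t,h})\leq MR_t$. Then for $j\in\{1,2\}$ and $y\in E$, with $C$ depending also on $M$,
\[
|\kappa_{j+2}(y)|\leq Cn^{-1/10}v^{(j+1)/2}\chi^{1/2}|y|,\qquad
|\kappa_{j+2}(e)|\leq Cn^{-1/10}v^{(j+2)/2}.
\]
\end{lem}

\begin{proof}
\emph{First case: $n\leq\bar n^{3/2}$.} Here $R_t=L^{-1}\bar n^{9/16}$. Let $\delta:=1/100$ and $\ell:=n^\delta\tau^{-1/2}$, so that $\ve\leq\ell\leq L$. Let $\xi:=\chi^{1/2}(\ell/L)^{d/2}$. By Lemma \ref{le:var} and $\chi\leq CL^2/n$,
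\[
\frac\chi v\leq C\Bigl(1+\frac{\bar n^{9(d-1)/8}}n\Bigr)\leq Cn^2 .
\]
Since $\ell/L=n^\delta\bar n^{-1/2}$ and $n^{2/3}\leq\bar n\leq n$, it follows that
\begin{equation}\label{in:small}
\frac{(n^\delta\xi)^2}v\leq Cn^{5\delta}\bigl(n^{-2/3}+n^{-1/4}\bigr)\leq Cn^{-1/5}.
\end{equation}
Partition $\dT$ into boxes $Q$ with sides between $\ell$ and $4\ell$. Let $e_Q,y_Q$ be the restrictions of $e,y$ to $Q$, and let $X_Q,Y_Q$ be the variables $(e_Q,\vp),(y_Q,\vp)$ minus their means. These are sub-Gaussian with variances $\chi|e_Q|^2\leq C\xi^2$ and $\chi|y_Q|^2$. Expand $\kappa_{j+2}(y)$ as the sum of the joint cumulants of $X_{Q_0},\dots,X_{Q_j},Y_{Q'}$. Let $D$ be the diameter of the union of these boxes, and let $C_0$ be a large constant.

Suppose $D\leq C_0\ell$. Write the cumulant in terms of moments, and truncate $X_{Q_1},\dots,X_{Q_j}$ at $n^\delta\xi$. Each truncation is active with probability at most $2\exp(-cn^{2\delta})$. By H\"older's inequality the cumulant is at most
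\[
C(n^\delta\xi)^j\bigl(\|X_{Q_0}\|_2\|Y_{Q'}\|_2+n^{-10}\chi\,|e_{Q_0}||y_{Q'}|\bigr).
\]
Suppose $D>C_0\ell$. The boxes then split into two groups at distance at least $D/10$. The cumulant is a combination of products of moments in which one factor is a covariance between the two groups. By \eqref{in:decay} it is at most
\[
C\xi^j\chi\,|e_{Q_0}||y_{Q'}|\exp(-cn^\delta D/\ell).
\]
A given box belongs to at most $C(D/\ell)^{3d}$ families of diameter at most $D$. Moreover $\sum_Q\|X_Q\|_2^2\leq v$, because the covariances are non-negative. Summing with the Cauchy--Schwarz inequality, we get
\[
|\kappa_{j+2}(y)|\leq C(n^\delta\xi)^j\Bigl(v^{1/2}\Bigl(\sum_Q\|Y_Q\|_2^2\Bigr)^{1/2}+n^{-10}\chi|y|\Bigr).
\]
The last sum is at most $\chi|y|^2$ in general, and at most $v$ for $y=e$. Both claims follow from \eqref{in:small}.

\emph{Second case: $n>\bar n^{3/2}$.} Here $R_t^2=(1+t)n^{-1/4}\geq\tau=\ve^{-2}$. If $n$ is bounded, then $v\geq c$ by Lemma \ref{le:var} and there is nothing to prove. For $n$ large, \eqref{in:cr} and the bound $\Hess H_{t,h}\geq t-C/\ve$ give
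\[
\frac{1-Cn^{-1/4}}{1+t}\leq\frac1J\leq v\leq\frac{1+Cn^{-1/4}}{1+t}.
\]
The variable $X:=s-J^{-1}\partial_eH_{t,h}$ therefore has variance $v-1/J\leq Cn^{-1/4}\chi$. The joint cumulant of $\partial_eH_{t,h}$ with two or more linear functions vanishes, because $\bE(e^{(y,\vp)}\partial_eH_{t,h})=(y,e)\,\bE e^{(y,\vp)}$. So we may replace one copy of $s$ by $X$ in $\kappa_{j+2}(y)$. H\"older's inequality gives $|\kappa_{j+2}(y)|\leq Cn^{-1/8}\chi^{(j+2)/2}|y|$, and here $\chi\leq Cv$.
\end{proof}

\section{A local limit theorem for the conserved mode}\label{se:llt}

We adjust the chemical potential so that the constraint holds on average. Set
\[
F_t(h,\theta):=\Lambda_t(h+\theta e)-\theta s_0+\tfrac12\zeta\theta^2,\qquad
\Phi_t(h):=\min_{\theta\in\dR}F_t(h,\theta).
\]
The minimiser $\theta_t(h)$ is unique and smooth. We call $\hat\nu_{t,h}:=\nu_{t,h+\theta_t(h)e}$ the centred measure. Under it, $\bE s=s_0-\zeta\theta_t(h)$. From now on, $A$, $v$ and $\kappa_i$ refer to $\hat\nu_{t,h}$, and we put
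\[
w:=v+\zeta,\qquad U:=\frac{|Ae|^2}w,\qquad \rho_t(h):=\rho^{2\alpha_0}(\hat\nu_{t,h}).
\]
Since $|Ae|^2\leq\chi v$, we have $0\leq U\leq\chi$. Implicit differentiation gives
\begin{equation}\label{eq:phi}
\nabla\theta_t=-\frac{Ae}w,\qquad\nabla\Phi_t=\mean(\hat\nu_{t,h}),\qquad
0\leq\Hess\Phi_t=A-\frac{Ae\otimes Ae}w\leq\chi_t .
\end{equation}
The relative entropy $\KL(\hat\nu_{t,h}|\hat\nu_{t,h+y})$ equals $\Phi_t(h+y)-\Phi_t(h)-(y,\nabla\Phi_t(h))$ minus $\frac12\zeta(\theta_t(h+y)-\theta_t(h))^2$. It is thus at most $\chi_t|y|^2/2$, and Lemma \ref{le:nu} yields
\begin{equation}\label{in:lip}
|\rho_t(h+y)-\rho_t(h)|\leq C\chi_t|y| .
\end{equation}
Completing a square, we find
\begin{equation}\label{eq:psi}
\bE_\nu\bigl(e^{(h,\vp)-t|\vp|^2/2}\gamma_\zeta(s-s_0)\bigr)=e^{\Phi_t(h)+\psi_t(h)},
\qquad e^{\psi_t(h)}:=\bE_{\hat\nu_{t,h}}\gamma_\zeta(s-\bE s).
\end{equation}
So $\psi_t$ is the difference between the canonical free energy and the Legendre transform $\Phi_t$. The aim of this section is the following estimate.

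\begin{prop}\label{pr:llt}
For all $t\geq0$ and $h\in E$,
\begin{equation}\label{in:crude}
-C\leq\psi_t(h)\leq C\log\bigl(1+n_t+\rho_t(h)\bigr).
\end{equation}
If moreover $\rho_t(h)\leq R_t$, then
\begin{equation}\label{in:sharp}
\bigl|\sqrt{2\pi w}\,e^{\psi_t(h)}-1\bigr|\leq Cn_t^{-1/10},\qquad
|\nabla\log w|\leq Cn_t^{-1/10}\chi_t^{1/2}.
\end{equation}
\end{prop}

Let $\bP_{t,h}$ be the law of the diffusion $dh_u=\nabla\Phi_u(h_u)\,du+dB_u$ started from $h$ at time $t$. Its drift is Lipschitz by \eqref{eq:phi}. Write $\hat\nu_u$, $w_u$ and $U_u$ for the quantities evaluated at $(u,h_u)$. With $\Delta$ the Laplacian on $E$, its space-time generator is
\[
\hat\cA:=\partial_t+\tfrac12\Delta+(\nabla\Phi,\nabla).
\]

\begin{lem}[Feynman--Kac formula]\label{le:fk}
The process $\exp\bigl(\psi_u(h_u)-\frac12\int_t^uU\bigr)$ is a bounded martingale under $\bP_{t,h}$, and
\[
e^{\psi_t(h)}=(2\pi\zeta)^{-1/2}\;\bE_{t,h}\exp\Bigl(-\frac12\int_t^\infty U_u\,du\Bigr).
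\]
On $[t,u]$, the density of $\bP_{t,h}$ with respect to Wiener measure is
\[
\exp\Bigl(\Phi_u(h_u)-\Phi_t(h)+\frac12\int_t^uU\Bigr).
\]
\end{lem}

\begin{proof}
Both $e^\Lambda$ and $e^{\Phi+\psi}$ are annihilated by $\partial_t+\frac12\Delta$. We have $\partial_t\Phi=\partial_t\Lambda$ and $\nabla\Phi=\nabla\Lambda$ at the point $h+\theta_t(h)e$, while $\Delta\Phi=\Delta\Lambda-U$ by \eqref{eq:phi}. Therefore
\[
\partial_t\Phi+\tfrac12\Delta\Phi+\tfrac12|\nabla\Phi|^2=-\tfrac12U,
\qquad\text{and so}\qquad\hat\cA e^\psi=\tfrac12Ue^\psi .
\]
The first equation and Girsanov's theorem give the density. The second gives the martingale. By Jensen's inequality, $e^{-\chi_u/2\zeta}\leq\sqrt{2\pi\zeta}\,e^{\psi_u}\leq1$, so we may let $u\to\infty$.
\end{proof}

\begin{lem}\label{le:tail}
For all $u\geq t$ and $x\geq0$,
\[
\bP_{t,h}\bigl(\rho^\alpha(\hat\nu_u)\geq\rho^{2\alpha}(\hat\nu_{t,h})+C\tau_u^{1/4}+x\bigr)\leq C\sqrt{1+u}\;e^{-cx^2}.
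\]
\end{lem}

\begin{proof}
We compare $\bP_{t,h}$ with the localisation in which the chemical potential is frozen at $\theta:=\theta_t(h)$. Let $\bP'$ be the law of $h_u=h+(u-t)\vp+B_{u-t}$, where $\vp$ has law $\hat\nu_{t,h}$. Under $\bP'$ the conditional law of $\vp$ is $\nu'_u:=\nu_{u,h_u+\theta e}$. The density of $\bP'$ with respect to Wiener measure is $\exp(F_u(h_u,\theta)-\Phi_t(h))$. By Lemma \ref{le:fk} and \eqref{in:chi},
\begin{equation}\label{in:dens}
\frac{d\bP_{t,h}}{d\bP'}\leq C\sqrt{1+u}\;e^{-\mathcal K},\qquad
\mathcal K:=F_u(h_u,\theta)-\Phi_u(h_u).
\end{equation}
Moreover $\mathcal K=\KL(\hat\nu_u|\nu'_u)+\frac12\zeta(\theta-\theta_u(h_u))^2$. Hence $W_2(\hat\nu_u,\nu'_u)^2\leq C\mathcal K$ by Lemma \ref{le:nu}.

Let $g$ be $g_0$ or one of the $g_r$. By Lemma \ref{le:nu} and \eqref{in:chi}, $g(\nu'_u)$ is a $C\chi_u$-Lipschitz function of $h_u$. It is therefore a $C$-Lipschitz function of $\vp$ and of a standard Gaussian vector. This pair satisfies a logarithmic Sobolev inequality with constant $C$. So $g(\nu'_u)$ has Gaussian concentration and bounded variance under $\bP'$. With \eqref{in:dens} we get
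\begin{equation}\label{in:conc}
\bP_{t,h}\bigl(|g(\hat\nu_u)-\bE'g(\nu'_u)|\geq x\bigr)\leq C\sqrt{1+u}\;e^{-cx^2}.
\end{equation}
By \eqref{in:hs}, $L^{-d}\,\bE'|\mean(\nu'_u)-\mean(\hat\nu_{t,h})|^2\leq C\tau_u^{1/2}$. The law of total variance then gives $\bE'g_r(\nu'_u)^2\geq g_r(\hat\nu_{t,h})^2-C\tau_u^{1/2}$. Consequently
\[
\bE'g_0(\nu'_u)\leq g_0(\hat\nu_{t,h})+C\tau_u^{1/4},\qquad
\bE'g_r(\nu'_u)\geq g_r(\hat\nu_{t,h})-C\tau_u^{1/4}.
\]
On the event in the statement, either $g_0$ deviates from its mean by at least $x$, or some $g_r$ deviates by at least $x+\alpha r^{-1/2}$. It remains to sum \eqref{in:conc} over the dyadic values of $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:llt}]
For the lower bound in \eqref{in:crude}, stop the martingale of Lemma \ref{le:fk} at $u=\max(t,1/\zeta)$. There $e^{\psi_u}\geq c\zeta^{-1/2}$, while $\exp(-\frac12\int_t^uU)\geq c\zeta^{1/2}$ by \eqref{in:chi}.

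We now show that $w^{-1/2}$ nearly solves the same equation as $e^\psi$. Let $\cA:=\partial_t+\frac12\Delta+(\nabla\Lambda,\nabla)$. Differentiating $\partial_t\Lambda+\frac12\Delta\Lambda+\frac12|\nabla\Lambda|^2=0$ in the direction $e$ gives
\[
\cA\,\partial_e\Lambda=0,\qquad\cA\,\partial_e^2\Lambda=-|Ae|^2 .
\]
If $\hat N(t,h):=N(t,h+\theta_t(h)e)$, the chain rule reads
\[
\hat\cA\hat N=\cA N+(\partial_eN)\,\hat\cA\theta+(\nabla\partial_eN,\nabla\theta)+\tfrac12(\partial_e^2N)\,|\nabla\theta|^2 .
\]
Apply this to $N=\partial_e\Lambda$, for which $\hat N+\zeta\theta=s_0$, and then to $N=\partial_e^2\Lambda$. We obtain
\begin{align*}
w\,\hat\cA\theta&=\frac{\kappa_3(Ae)}w-\frac{\kappa_3(e)|Ae|^2}{2w^2},\\
\hat\cA w&=-|Ae|^2+\kappa_3(e)\,\hat\cA\theta-\frac{\kappa_4(Ae)}w+\frac{\kappa_4(e)|Ae|^2}{2w^2},\\
(\nabla w,y)&=\kappa_3(y)-\frac{\kappa_3(e)(Ae,y)}w .
\end{align*}
It follows that
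\[
\hat\cA\,w^{-1/2}=\bigl(\tfrac12U+\mathcal E\bigr)w^{-1/2},\qquad
\mathcal E:=-\frac{\hat\cA w+|Ae|^2}{2w}+\frac{3|\nabla w|^2}{8w^2}.
\]
The cumulants and $w$ are bounded above, so $|\mathcal E|\leq Cw^{-4}$ everywhere. Suppose that $\rho^{\alpha_0}(\hat\nu_{t,h})\leq CR_t$. Inserting Lemma \ref{le:cum} and $|Ae|\leq\sqrt{\chi v}$ in the three formulas gives
\[
|\hat\cA\theta|\leq Cn^{-1/10}\chi w^{-1/2},\qquad
|\nabla w|\leq Cn^{-1/10}\chi^{1/2}w,\qquad
|\mathcal E|\leq Cn^{-1/10}\chi .
\]
In particular, the second bound in \eqref{in:sharp} holds.

Fix $(t,h)$ and set
\[
I(u):=\bE_{t,h}\Bigl(w_u^{-1/2}\exp\Bigl(-\frac12\int_t^uU\Bigr)\Bigr).
\]
Then $I(t)=w^{-1/2}$, and $I(\infty)=\sqrt{2\pi}\,e^{\psi_t(h)}$ by Lemma \ref{le:fk}. By It\^o's formula, $I'(u)$ is the same expectation with an extra factor $\mathcal E$. There is no integrability issue, since $w\geq\zeta$.

Let $T$ be the first time $u\geq t$ at which $R_u\geq\rho_t(h)$, and let $u\geq T$. Apply Lemma \ref{le:tail} with $\alpha=\alpha_0$ and $x=R_u$. By \eqref{in:R}, we have $\rho^{\alpha_0}(\hat\nu_u)\leq CR_u$ outside an event of probability at most $C\exp(-cn_u^{1/12})$. Lemmas \ref{le:tail} and \ref{le:var} also give $\bE_{t,h}w_u^{-9}\leq Cn_u^C$. Using the Cauchy--Schwarz inequality on the exceptional event, we get
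\[
|I'(u)|\leq Cn_u^{-1/10}\chi_uI(u)+Cn_u^{-10}\qquad(u\geq T).
\]
Gronwall's lemma yields
\[
|I(\infty)-I(T)|\leq Cn_T^{-1/10}\bigl(I(T)+1\bigr).
\]
If $\rho_t(h)\leq R_t$, then $T=t$ and $I(T)=w^{-1/2}\geq c$, which proves \eqref{in:sharp}. In general $I(T)\leq Cn_T^C$, and $n_T\leq\max(n_t,\rho_t(h)^{24})$ by \eqref{in:R}. This proves the upper bound in \eqref{in:crude}.
\end{proof}

\section{Derivation of a defective logarithmic Sobolev inequality}\label{se:def}

In this section we prove that
\begin{equation}\label{in:def}
\Ent_\mu(f^2)\leq C\,\bE_\mu|\nabla f|^2+C\,\bE_\mu(f^2).
\end{equation}
The proof uses the following lemma, which is established afterwards. It says that $\mu_{t,h}$ obeys almost the same covariance bound as $\nu_{t,h}$, up to an error governed by a function $Z_t(h)$ which vanishes for most fields.

\begin{lem}\label{le:key}
There exist a constant $C$ and functions $Z_t:E\to[0,\infty)$ such that the following hold, with $\tilde\chi_t:=\chi_t\bigl(1+C(1+t)^{-1/80}\bigr)$.
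\begin{itemize}
\item[\emph{(a)}] For all $t$, $h$ and every probability measure $q$,
\begin{align*}
\tfrac12|\mean(q)-\mean(\mu_{t,h})|^2&\leq\tilde\chi_t\,\KL(q|\mu_{t,h})+C(1+t)^{-79/80}\log(1+Z_t(h)),\\
\|\Cov_{\mu_{t,h}}\|&\leq\tilde\chi_t+C\chi_t\log(1+Z_t(h)).
\end{align*}
\item[\emph{(b)}] Either $Z_t(h)=0$ or $Z_t(h)\geq c(1+t)^{9/16}$.
\item[\emph{(c)}] If $\vp$ has law $\mu$ and $h_t=t\vp+B_t$, then $Z_t(h_t)\geq x$ with probability at most $Ce^{-cx^2}$, for all $t\geq0$ and $x>0$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of \eqref{in:def}]
Let $q:=f^2\mu$ be a probability measure, so that $\mathsf H(0)=\Ent_\mu(f^2)$. Write $Z_t$ for $Z_t(h_t)$. By \eqref{eq:loc} and (a),
\[
-\mathsf H'(t)\leq\tilde\chi_t\mathsf H(t)+C(1+t)^{-79/80}\,\bE_q\log(1+Z_t).
\]
By \eqref{in:chi}, $\exp\int_0^t\tilde\chi\leq C(1+t)$. Integrating and using \eqref{in:end}, we obtain
\[
\mathsf H(0)\leq C\,\bE_\mu|\nabla f|^2+C\int_0^\infty(1+t)^{1/80}\,\bE_q\log(1+Z_t)\,dt .
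\]
Since $\frac{16}9\cdot\frac{41}{40}<\frac{19}{10}$, property (b) gives
\[
(1+t)^{41/40}\log(1+Z_t)\leq CZ_t^{19/10}.
\]
The law of $h_t$ under $q$ has relative entropy at most $\mathsf H(0)$ with respect to its law under $\mu$. By (c) and the entropy inequality, $\bE_qZ_t^2\leq C(1+\mathsf H(0))$. Therefore
\[
\mathsf H(0)\leq C\,\bE_\mu|\nabla f|^2+C\bigl(1+\mathsf H(0)\bigr)^{19/20}\int_0^\infty(1+t)^{-81/80}dt .
\]
The exponent $19/20$ is less than one, so \eqref{in:def} follows from Young's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:key}]
Let $t_*:=C_1\ve^{-2}$, with $C_1$ a large constant. Define
\[
Z_t(h):=\rho_t(h)\ \text{ if }t\leq t_*\text{ and }\rho_t(h)>R_t/2,\qquad Z_t(h):=0\ \text{ otherwise}.
\]
Property (b) follows from \eqref{in:R}. For the same reason, $n_t\leq CZ_t(h)^{16}$ whenever $Z_t(h)>0$.

\emph{Proof of (c).} By \eqref{eq:psi}, the law of $(h_u)_{u\leq t}$ under $\mu$ has density $\exp\bigl((\Phi_t+\psi_t)(h_t)-(\Phi_0+\psi_0)(0)\bigr)$ with respect to Wiener measure. By Lemma \ref{le:fk} and \eqref{in:crude}, its density with respect to $\bP_{0,0}$ is at most
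\[
e^{\psi_t(h_t)-\psi_0(0)}\leq C(1+n_t+\rho_t(h_t))^C .
\]
The measure $\hat\nu_{0,0}$ has the constant field $\theta_0(0)e$. Under it, $\bE s+\zeta\theta_0(0)=s_0$, and the two terms on the left have the same sign. Thus $g_0(\hat\nu_{0,0})\leq|m|$, and $\rho^{4\alpha_0}(\hat\nu_{0,0})\leq CL^{1/10}$ by Lemma \ref{le:var}. Lemma \ref{le:tail} with $\alpha=2\alpha_0$ gives
\[
\bP_{0,0}\bigl(\rho_t(h_t)\geq CL^{1/10}+C(1+t)^{1/4}+x\bigr)\leq C\sqrt{1+t}\;e^{-cx^2}.
\]
It is enough to consider $t\leq t_*$ and $x\geq R_t/2$. Then $L^{1/10}+(1+t)^{1/4}\leq Cx^{4/5}$ and $n_t\leq Cx^{16}$ by \eqref{in:R}. The shift and the polynomial factors are absorbed by the Gaussian tail, which proves (c).

\emph{Proof of (a).} If $t>t_*$, the Hamiltonian of $\mu_{t,h}$ has Hessian at least $t-C\sqrt t$. Linear functions are then sub-Gaussian with variance $\tilde\chi_t$, and (a) follows from the entropy inequality.

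Let $t\leq t_*$ and $X:=\vp-\nabla\Phi_t(h)$. By \eqref{eq:psi} and \eqref{eq:phi},
\begin{equation}\label{in:lap}
\log\bE_{\mu_{t,h}}e^{(y,X)}\leq\tfrac12\chi|y|^2+\psi_t(h+y)-\psi_t(h).
\end{equation}
By \eqref{in:crude} and \eqref{in:lip},
\begin{equation}\label{in:psi}
\psi_t(h+y)-\psi_t(h)\leq C\log(1+n+\rho_t(h))+Cn^{-1}\chi|y|^2 .
\end{equation}

Suppose first that $Z:=Z_t(h)>0$. The right-hand side of \eqref{in:lap} is at most $\frac12\chi'|y|^2+D$, with $\chi':=\chi(1+C/n)$ and $D:=C\log(1+Z)\geq c$. The entropy inequality gives
\[
|\bE_qX|\leq\sqrt{2\chi'(\KL(q|\mu_{t,h})+D)},\qquad|\bE_{\mu_{t,h}}X|\leq\sqrt{2\chi'D}.
\]
The first bound in (a) follows from $(\sqrt{K+D}+\sqrt D)^2\leq(1+\eta)K+4D/\eta$, used with $\eta=(1+t)^{-1/80}$. For the second, the convexity of $x\mapsto\cosh\sqrt x$ gives $\cosh\|(y,X)\|_2\leq\exp(\frac12\chi'|y|^2+D)$. It suffices to take $\chi'|y|^2=D$.

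Suppose now that $\rho_t(h)\leq R_t/2$, and let $\eta:=n^{-1/20}$. We claim that
\begin{equation}\label{in:good}
\psi_t(h+y)-\psi_t(h)\leq C\eta\,(1+\chi|y|^2)\qquad\text{for all }y\in E .
\end{equation}
If $n$ is bounded, or if $\chi|y|^2\geq n^{1/10}$, this follows from \eqref{in:psi}. In the remaining case $\rho_t$ varies by at most $Cn^{1/20}$ on the segment from $h$ to $h+y$, by \eqref{in:lip}. Since $R_t\geq cn^{1/16}$ and $n$ is large, $\rho_t\leq R_t$ on that segment. Then \eqref{in:sharp} gives $|\psi_t(h+y)-\psi_t(h)|\leq Cn^{-1/10}(1+n^{1/20})$, and the claim is proved.

It remains to remove the additive term in \eqref{in:good}. For a unit vector $y$, let $Y:=\chi^{-1/2}(y,X)$. By \eqref{in:lap} and \eqref{in:good},
\[
\log\bE e^{rY}\leq\tfrac12r^2+C\eta(1+r^2)\qquad(r\in\dR).
\]
Jensen's inequality gives $|\bE Y|\leq C\eta^{1/2}$. So the function $k(r):=\log\bE e^{r(Y-\bE Y)}$ satisfies
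\begin{equation}\label{in:k}
k(r)\leq\tfrac12\bigl(1+C\eta^{1/4}\bigr)r^2
\end{equation}
for $|r|\geq\eta^{1/4}$. The exponential moments of $Y$ are bounded, so $|k'''|\leq C$ on $[-1,1]$. Taylor's formula at $r=\eta^{1/4}$ shows that $k''(0)\leq1+C\eta^{1/4}$. A second use of Taylor's formula extends \eqref{in:k} to $|r|\leq\eta^{1/4}$. Since $\eta^{1/4}\leq(1+t)^{-1/80}$, linear functions are sub-Gaussian with variance $\tilde\chi_t$ under $\mu_{t,h}$. This gives (a) with $Z_t(h)=0$.
\end{proof}

\section{Derivation of the Poincar\'e and logarithmic Sobolev inequalities}\label{se:ls}

We first prove a weak Poincar\'e inequality, and then combine it with \eqref{in:def}. This way of removing a defect is classical, see \cite{Ai} and \cite[Chapters 5 and 7]{BGL}.

\begin{proof}[Proof of the Poincar\'e inequality for $\mu$]
Let $N\geq2$ and let $f$ be bounded. By Lemma \ref{le:key} (b),
\[
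\log(1+Z_t)\leq\log(1+N)\,1_{\{t\leq CN^2\}}+\log(1+Z_t)\,1_{\{Z_t>N\}}.
\]
By (b) and (c), the last term has expectation at most $Ce^{-c(N^2+t)}$ under $\mu$. Hence \eqref{eq:loc} and (a) give
\[
-\mathsf V'(t)\leq\bigl(\tilde\chi_t+C\chi_t\log N\,1_{\{t\leq CN^2\}}\bigr)\mathsf V(t)+Ce^{-c(N^2+t)}\|f\|_\infty^2 .
\]
Integrating and using \eqref{in:chi} and \eqref{in:end}, we get
\begin{equation}\label{in:weak}
\Var_\mu(f)\leq e^{C(\log N)^2}\Bigl(\bE_\mu|\nabla f|^2+e^{-cN^2}\|f\|_\infty^2\Bigr).
\end{equation}
Now let $g\geq0$ vanish on a set of $\mu$-measure at least $1/2$, with $\bE_\mu g^2=1$. For $M>1$ we have $\bE_\mu\min(g,M)^2\leq2\Var_\mu\min(g,M)$. We also have $\bE_\mu(g^21_{\{g>M\}})\leq(\Ent_\mu(g^2)+1)/\log M^2$. By \eqref{in:weak} and \eqref{in:def},
\[
1\leq2e^{C(\log N)^2}\Bigl(\bE_\mu|\nabla g|^2+e^{-cN^2}M^2\Bigr)+\frac{C\,\bE_\mu|\nabla g|^2+C}{\log M}.
\]
Choose $M$ and then $N$ so that the terms without gradient add up to at most $1/2$. This gives $\bE_\mu g^2\leq C\,\bE_\mu|\nabla g|^2$. Applying it to the positive and negative parts of $f$ minus a median, we obtain $\Var_\mu(f)\leq C\,\bE_\mu|\nabla f|^2$.
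\end{proof}

\begin{proof}[Proof of \eqref{in:soft} and of Theorem \ref{th:main}]
Rothaus' lemma \cite[Chapter 5]{BGL} states that
\[
\Ent_\mu(f^2)\leq\Ent_\mu\bigl((f-\bE_\mu f)^2\bigr)+2\Var_\mu(f).
\]
Apply \eqref{in:def} to $f-\bE_\mu f$, and then the Poincar\'e inequality. This proves \eqref{in:soft} with a constant independent of $\ve$, $L$, $m$ and $\zeta$. For fixed $\ve$ and $L$, the measure $\mu$ converges weakly to $\mu_m$ as $\zeta\to0$. Applying \eqref{in:soft} to $\vp\mapsto f(\vp-(s-s_0)e)$ gives \eqref{in:main}, first for $f$ bounded with bounded gradient, and then in general by truncation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:cont}]
Fix $\zeta$ and a cylinder function $f$, and let $\ve\to0$ in \eqref{in:soft}. All the integrands are bounded continuous functions of finitely many Fourier modes. So the inequality holds for the probability measure proportional to $\gamma_\zeta(s-s_0)\,\nu^L$. Apply the Lebesgue--Besicovitch differentiation theorem to a countable convergence determining family of functions. It shows that, for almost every $m$, this measure converges weakly to $\mu^L_m$ as $\zeta\to0$. This gives the first inequality. The second is the Poincar\'e inequality on the torus, applied to the mean zero function $\delta f/\delta\vp$.
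\end{proof}

\end{document}
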